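\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{fact}[lem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Lbb}{\mathbb L}
\newcommand{\Wbb}{\mathbb W}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Lie}{\mathcal L_X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bb}{\mathbf b}
\newcommand{\cc}{\mathbf c}
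\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\title[Hitchin zeta functions and Poincar\'e series at zero]{Zeta functions and Poincar\'e series\\ of Hitchin representations at zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a Hitchin representation of a closed surface group of genus $g$ into $\PSL(d,\R)$, we measure lengths by any non-zero non-negative combination of the fundamental weights. We prove that the Ruelle zeta function vanishes at $0$ to order exactly $2g-2$, and that the Poincar\'e series is regular at $0$ with value $1/(2-2g)$. This extends theorems of Dyatlov--Zworski and Dang--Rivi\`ere to the whole Hitchin component, and answers for these representations a question of Guedes Bonthonneau--Lefeuvre--Weich. The proofs take place on the analytic Axiom A flows of Delarue--Monclair--Sanders. Both results hold for products of Hitchin representations, and there we show that the order of vanishing can jump if a weight has a negative coefficient.
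\end{abstract}

\maketitle

\section{Introduction}

The Ruelle zeta function and the Poincar\'e series of a closed negatively curved surface $\Sigma$ are defined by lengths, but their behaviour at $s=0$ is topological. The first vanishes to order $-\chi(\Sigma)$, by Fried \cite{Fr86} in constant curvature and Dyatlov--Zworski \cite{DZ17} in general. The second takes the value $1/\chi(\Sigma)$, by Dang--Rivi\`ere \cite{DR24}. In variable curvature both proofs use that the geodesic flow is a smooth contact Anosov flow in dimension three.

Hitchin representations $\pi_1(\Sigma)\to\PSL(d,\R)$ also assign lengths to closed curves. These lengths are the periods of Sambarino's refraction flows \cite{Sa24}, which a priori are only H\"older continuous, so it is not even clear that the two functions make sense at $0$. Meromorphic continuation of the zeta function is due to Pollicott--Sharp \cite{PS24} for surface groups and the spectral radius. Delarue--Monclair--Sanders \cite{DMS1,DMS2} proved it for all Anosov subgroups, by realizing every refraction flow as the basic set of a real analytic Axiom A flow.

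Guedes Bonthonneau--Lefeuvre--Weich \cite{GLW26} then continued the Poincar\'e series as well. They raised the question whether its value at zero, and the order of the zeta function there, are topological invariants. For the Poincar\'e series they suggest that Hitchin representations close to the Fuchsian locus should be within reach. In this article we treat both functions on the entire Hitchin component.

Throughout, $\Sigma$ is a closed oriented surface of genus $g\geq2$ and $\Gamma=\pi_1(\Sigma)$. We fix
\[
\rho=(\rho_1,\dots,\rho_m):\Gamma\to G=\PSL(d_1,\R)\times\dots\times\PSL(d_m,\R),\qquad d_i\geq 2,
\]
where every $\rho_i$ is Hitchin, and we identify $\Gamma$ with its image. The main case is $m=1$, but our proof for the Poincar\'e series needs products even then.

\subsection{Length functions}
Let $\fa$ be the space of traceless diagonal matrices in the Lie algebra $\fg$ of $G$. Let $\Delta$ be the set of simple roots, $r=|\Delta|$, and $(w_\alpha)_{\alpha\in\Delta}$ the fundamental weights. The Jordan and Cartan projections $\lambda,\mu:G\to\fa$ list the logarithms of the moduli of the eigenvalues and of the singular values.

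\begin{definition}
A linear form $\bb=\sum_\alpha b_\alpha w_\alpha\in\fa^*$ is \emph{admissible} if $\bb(\lambda(\gamma))\geq c\|\lambda(\gamma)\|$ for some $c>0$ and all $\gamma\in\Gamma$. It is \emph{dominant} if $\bb\neq0$ and all $b_\alpha\geq0$.
\end{definition}

Dominant forms are admissible. They include the Hilbert length and the logarithm of the spectral radius in any non-trivial irreducible representation of $G$. For admissible $\bb$ and $\operatorname{Re}s\gg1$, set
\[
\zeta_\bb(s)=\prod_{[\gamma]\text{ primitive}}\big(1-e^{-s\bb(\lambda(\gamma))}\big),\qquad
\eta_\bb(s)=\sum_{\gamma\in\Gamma}e^{-s\bb(\mu(\gamma))}.
\]
The product runs over primitive conjugacy classes, and the sum includes the identity. Both functions continue meromorphically to $\C$. Our $\zeta_\bb$ is the reciprocal of the one in \cite{DMS2}.

\subsection{Results}

\subsubsection{Ruelle zeta functions}
\begin{introthm}\label{thmA}
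If $\bb$ is dominant, then $\zeta_\bb$ vanishes at $s=0$ to order exactly $2g-2$.
\end{introthm}

\begin{introcor}\label{corB}
The unmarked length spectrum of a Hitchin representation, taken with multiplicities and for any dominant form, determines the genus.
\end{introcor}

\subsubsection{Poincar\'e series}
\begin{introthm}\label{thmC}
If $\bb$ is dominant, then $\eta_\bb$ is holomorphic at $s=0$ and
\[
\eta_\bb(0)=\frac1{\chi(\Sigma)}.
\]
\end{introthm}

\subsubsection{Admissible forms}
In general, dominance cannot be weakened to admissibility.
\begin{introthm}\label{thmD}
For every admissible $\bb$ one has $\ord_{s=0}\zeta_\bb\geq2g-2$. In every genus there are a pair of Fuchsian representations and an admissible $\bb$ for which the inequality is strict.
\end{introthm}

\subsection{Hitchin flows vs.\ geodesic flows}
The idea we take from \cite{DMS2} is to work on the ambient Axiom A manifold rather than on its basic set. There the flow is smooth, it preserves a $1$-form with explicit differential, and the resolvent of Dyatlov--Guillarmou \cite{DG16,DG18} is available.

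The price is that the manifold is non-compact and of high dimension, and that zero becomes a more degenerate resonance. For a geodesic flow on a surface, the two extreme degrees carry one resonant state each. Here they carry $r$ states each, because every simple root has entropy one \cite{PoS17}. These states come from splitting the limit curve into $r$ currents, which are not closed when $r>1$. We show that their contribution cancels because a certain Markov matrix is irreducible.

The order at zero is known to be unstable in other settings: it jumps under perturbations of hyperbolic $3$-manifolds \cite{CDDP}. Recent results for twisted zeta functions are in \cite{HT26}, and surfaces with boundary are treated in \cite{Ha18,Ch22}.

Several ingredients have precedents. We follow \cite{DZ17} in comparing closed resonant states with cohomology and in excluding Jordan blocks by positivity; see also \cite{DR20}. The role of winding cycles and time changes was brought out in \cite{CP20}. The interpretation of $\eta(0)$ as a linking number is that of \cite{DR24}. The measures $m_\alpha$ below are the Liouville currents of \cite{La07,MZ19}.

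\subsection{Further questions and outlook}
We do not treat the other $\Theta$-positive representations, such as maximal ones. We also do not know whether the jump in Theorem \ref{thmD} occurs for a single Hitchin representation. In particular, the length functions given by simple roots remain open when $d\geq3$.

\subsection{Structure of the paper and proof strategy}
Section \ref{sec:background} recalls Hitchin representations and their flow spaces. Section \ref{sec:currents} constructs the currents on the limit curve. Section \ref{sec:res} identifies the resonant states at zero in all degrees but one, and Section \ref{sec:order} deals with the remaining degree and proves Theorem \ref{thmA}. In Section \ref{sec:poincare} we show that $\eta_\bb(0)$ does not depend on the dominant form $\bb$. Adding a Fuchsian factor to $\rho$ then reduces Theorem \ref{thmC} to a hyperbolic surface. Section \ref{sec:examples} contains examples and completes the proof of Theorem \ref{thmD}.

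\section{Background}\label{sec:background}

\subsection{Hitchin representations}
Let $K<G$ be the product of the projective orthogonal groups, $A=\exp\fa$, and $M$ the centralizer of $A$ in $K$, which is finite. Let $\F$ be the product of the manifolds of full flags and $n=\dim\F$. It is orientable, and $G$ preserves its orientation. Let $x_0,y_0\in\F$ be the standard flag and its opposite, and let $\iota$ be the opposition involution of $\Delta$.

A simple root $\alpha$ singles out one subspace of a flag, hence a projection of $\F$ to a Grassmannian $\F_\alpha$. Moving only this subspace defines a $G$-invariant line bundle $D_\alpha\subset T\F$. At the base points, $D_\alpha(x_0)=\fg_{-\alpha}$ and $D_{\iota\alpha}(y_0)=\fg_\alpha$.

\begin{fact}\label{fact:hitchin}~
\begin{enumerate}
\item $\Gamma$ is $\Delta$-Anosov, and the eigenvalues of $\mathrm{Ad}(\gamma)$ are positive for all $\gamma\in\Gamma$ \cite{La06}. Let $\xi:\partial_\infty\Gamma\to\F$ be the limit map and $\Lambda$ its image. If $\gamma_j=k_j\exp(\mu(\gamma_j))k_j'^{-1}$, with $k_j,k_j'\in K$, tends to $z\in\partial_\infty\Gamma$, then $k_jx_0\to\xi(z)$ \cite{GGKW}.
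\item The projection $\xi^\alpha$ of $\xi$ to $\F_\alpha$ is a homeomorphism onto a $C^1$ circle. Its tangent line at $\xi^\alpha(z)$ is the image of $D_\alpha(\xi(z))$ \cite{PoS17,PSW21}.
\item For each $\alpha\in\Delta$, the number of conjugacy classes with $\alpha(\lambda(\gamma))\leq t$ grows with exponential rate $1$ \cite{PoS17}.
\end{enumerate}
\end{fact}

\subsection{Flow spaces}
Fix an admissible $\bb$. Let $\Wbb=G/M$ and $\Lbb_\bb=\Wbb/\exp(\ker\bb)$. Right translation by $A$ induces a flow $\phi^t$ on $\Lbb_\bb$, normalized so that $\exp Y$ acts as $\phi^{\bb(Y)}$. We call its generator $X$. The maps $\pi_+(h)=hx_0$ and $\pi_-(h)=hy_0$ identify the orbit space with the set of transverse pairs of flags. Put
\[
\Omega=\{(x,y)\text{ transverse}\mid\forall z\in\partial_\infty\Gamma:\ x\pitchfork\xi(z)\text{ or }\xi(z)\pitchfork y\}.
\]
Let $\widetilde\M$ be the part of $\Lbb_\bb$ above $\Omega$, and $\M=\Gamma\backslash\widetilde\M$. The \emph{tails} $W^s,W^u\subset\M$ are the images of $\pi_+^{-1}(\Lambda)$ and $\pi_-^{-1}(\Lambda)$, and $\K=W^s\cap W^u$.

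\begin{fact}[{\cite[Sections 7 and 8]{DMS2}}]\label{fact:dms}
The set $\Omega$ is open, and $\Gamma$ acts freely and properly on $\widetilde\M$. The flow on $\M$ is Axiom A with unique basic set $\K$. Its unstable and stable bundles are $\pi_+^*T\F$ and $\pi_-^*T\F$. Closed orbits correspond to non-trivial conjugacy classes $[\gamma]$ and have period $\bb(\lambda(\gamma))$. Moreover,
\begin{equation}\label{eq:escape}
p_j\to p,\quad \phi^{t_j}p_j\to q,\quad t_j\to+\infty\qquad\Longrightarrow\qquad p\in W^s,\quad q\in W^u.
\end{equation}
\end{fact}

All that follows remains true if $\Omega$ is replaced by a smaller $\Gamma$-invariant open set containing every transverse pair with an entry in $\Lambda$. We will use this freedom.

Let $\theta$ be the $\fa$-component of the Maurer--Cartan form, viewed on $\Wbb$. For $\cc\in\fa^*$, the form $d(\cc\circ\theta)$ is pulled back from the orbit space, where it equals $-\cc([\cdot,\cdot]_\fa)$ at $(x_0,y_0)$. It thus defines a closed $2$-form $\omega_\cc$ on $\M$ with $\iota_X\omega_\cc=0$.

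Choose a smooth section of the principal $\ker\bb$-bundle $\Gamma\backslash\Wbb\to\M$, and let $\tau_\cc$ be the pull-back of $\cc\circ\theta$. Then $\tau_\cc$ is linear in $\cc$, $d\tau_\cc=\omega_\cc$, and $\tau_\cc(X)$ has periods $\cc(\lambda(\gamma))$. We abbreviate $\tau_\alpha=\tau_{w_\alpha}$, $\omega_\alpha=\omega_{w_\alpha}$ and $\tau=\tau_\bb$, so that
\[
\tau(X)=1,\qquad d\tau=\sum_\alpha b_\alpha\omega_\alpha,\qquad \Lie\tau=0 .
\]
Periodic measures are dense among the invariant probability measures on $\K$. Hence, for admissible $\cc$, the function $\tau_\cc(X)$ has positive mean for every such measure.

\subsection{Tails and changes of length function}
For compact $B\subset\M$, set
\[
B^+=W^u\cup\bigcup_{t\geq0}\phi^tB,\qquad B^-=W^s\cup\bigcup_{t\leq0}\phi^tB.
\]
These sets are closed by \eqref{eq:escape}.

\begin{lem}\label{lem:tails}~
\begin{enumerate}
\item Compact subsets of $W^s$ (resp.\ $W^u$) converge uniformly to $\K$ in forward (resp.\ backward) time.
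\item $B^+\cap B^-$ is compact, and it shrinks to $\K$ when $B$ does.
\item $\K$ and $W^u$ are oriented topological manifolds of dimensions $3$ and $n+2$. The inclusion $\K\subset W^u$ is a homotopy equivalence, and $H^1(\Gamma,\R)\to H^1(\K,\R)$ is an isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The stable space at the class of $h\in G$ is identified with the sum of the positive root spaces. The map $Y\mapsto h\exp Y$ sends the stable bundle of $\K$ onto $W^s$ and intertwines $d\phi^t$ with $\phi^t$. The case of $W^u$ is symmetric.

(2) We may assume $\K\subset B$. By (1), it suffices to bound the orbit segments with both ends in $B$. Let $B_1$ be a compact neighbourhood of $B\cup\bigcup_{t\geq0}\phi^t(B\cap W^s)$. Suppose that a sequence of such segments is unbounded, and let $q\in\partial B_1$ be a limit of their first exit points from $B_1$. The time remaining after the exit tends to infinity, so $q\in W^s$.

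If the exit times have a bounded subsequence, then $q\in\phi^t(B\cap W^s)$ for some $t\geq0$. Otherwise $q\in W^u$, and so $q\in\K$. Both contradict $q\in\partial B_1$.

For the last claim, the backward orbit of a point outside $W^u$ is closed and misses $\K$, by \eqref{eq:escape}. So the point is not in $B^+$ for small $B$. The same applies to $W^s$ and $B^-$.

(3) The lifts of both sets to $\widetilde\M$ fibre equivariantly over the oriented circle $\partial_\infty\Gamma$, with oriented contractible fibres. Both sets are therefore homotopy equivalent to $T^1\Sigma$, and $H^1(T^1\Sigma,\R)=H^1(\Sigma,\R)$ because $\chi(\Sigma)\ne0$.
\end{proof}

We represent classes in $H^1(\Gamma,\R)$ by smooth closed $1$-forms $\vartheta$ on $\M$ that are exact on $\widetilde\M$.

\begin{lem}\label{lem:timechange}
Let $\cc$ be admissible. After shrinking $\Omega$, there is a diffeomorphism from $\M$ to the manifold associated to $\cc$ which lifts the identity of $\Omega$ and preserves the direction of the flow. It pulls the invariant $1$-form back to $\tau_\cc$ plus an exact form.
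\end{lem}

\begin{proof}
Our section, followed by the projection $\Wbb\to\Lbb_\cc$, is a map over the identity of $\Omega$ with speed $v=\tau_\cc(X)$ along orbits. Following it by the flow for a time given by $u\in C^\infty(\M)$ changes $v$ into $v+Xu$. Long time averages of $v$ are positive on $\K$, so we may arrange $v>0$ near $\K$.

By Lemma \ref{lem:tails}(2), there are a compact neighbourhood $B$ of $\K$ and $\kappa\in C_c^\infty(\{v>0\},[0,1])$ with $\kappa=1$ on $B^+\cap B^-$. Keep only the orbits that meet the interior of $B$. For $p$ in this interior, set
\[
u(\phi^tp)=\int_0^t\big((1-\kappa)(1-v)\big)(\phi^{t'}p)\,dt' .
\]
This is well defined, since $\kappa=1$ between two visits to $B$. The new speed $\kappa v+1-\kappa$ is bounded below by a positive constant, so the new map is a diffeomorphism.
\end{proof}

\section{Currents on the limit curve}\label{sec:currents}

We regard currents as real differential forms with distributional coefficients. Orient $\partial_\infty\Gamma$. By Fact \ref{fact:hitchin}(2), the velocity of the $C^1$ circle $\xi^\alpha$ lifts uniquely to $D_\alpha$ along $\xi$. Integrating $1$-forms against this lift defines a $\Gamma$-invariant current $J_\alpha$ on $\F$. It has degree $n-1$ and support $\Lambda$.

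\begin{lem}\label{lem:sum}
The curve $\xi$ is rectifiable, and $\sum_\alpha J_\alpha$ is the current of integration over it. In particular, this sum is closed.
\end{lem}

\begin{proof}
Embed $\F$ in $\prod_\alpha\F_\alpha$. Each component of $\xi$ is continuous and of bounded variation, so $d\xi$ is the sum of the vector measures $d\xi^\alpha$. Under the embedding, $D_\alpha$ is tangent to the factor $\F_\alpha$. Hence $d\xi^\alpha$ is exactly the lift used to define $J_\alpha$.
\end{proof}

The following currents descend to $\M$:
\[
T_\alpha=\pi_-^*J_{\iota\alpha},\qquad T=\sum_\alpha T_\alpha,\qquad T^+_\alpha=\pi_+^*J_\alpha,\qquad T^+=\sum_\alpha T^+_\alpha .
\]
They are killed by $\iota_X$ and $\Lie$. Up to sign, $T$, $T^+$ and $T\wedge T^+$ are the currents of integration over $W^u$, $W^s$ and $\K$. The last product is locally a tensor product.

Let $N^\pm\subset T^*\M$ be the flow-invariant cone of non-zero covectors pulled back by $\pi_\pm$. Then $\WF(T_\alpha)\subset N^-$ and $\WF(T^+_\alpha)\subset N^+$.

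\begin{definition}
$\D^j$ is the space of currents $u$ of degree $n-1+j$ on $\M$ such that $\supp u\subset B^+$ for some compact $B$ and $\WF(u)\cap N^+=\emptyset$. For $u\in\D^3$ we set $\langle u\rangle=\int_\M u\wedge T^+$.
\end{definition}

The integral makes sense by Lemma \ref{lem:tails}(2), and $\langle du\rangle=0$ for $u\in\D^2$ by Stokes' theorem. A current of top degree killed by $\iota_X$ is zero. Consequently,
\begin{equation}\label{eq:replace}
\langle\vartheta\wedge u\rangle=\langle\vartheta(X)\,\tau\wedge u\rangle\qquad\text{for every $1$-form $\vartheta$ and every $u\in\D^2$ with }\iota_Xu=0.
\end{equation}
Define currents $S_\alpha\in\D^2$, flow-invariant measures $m_\alpha$ on $\K$, and a matrix $L$ by
\[
S_\alpha=\omega_\alpha\wedge T,\qquad \int f\,dm_\alpha=\langle f\tau\wedge S_\alpha\rangle,\qquad L_{\alpha\alpha'}=\int\tau_{\alpha'}(X)\,dm_\alpha .
\]

\begin{lem}\label{lem:measures}
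For a suitable orientation of $\M$, the following hold.
\begin{enumerate}
\item $\omega_\alpha\wedge T_{\alpha'}=0$ and $\omega_\alpha\wedge T^+_{\alpha'}=0$ for $\alpha'\neq\alpha$.
\item Locally, $m_\alpha$ has a positive continuous density with respect to the product of the arc length on $\xi^\alpha$, the arc length on $\xi^{\iota\alpha}$, and $dt$.
\item All $L_{\alpha\alpha'}$ are positive, and $m_\alpha(\K)=\sum_{\alpha'}L_{\alpha\alpha'}b_{\alpha'}$.
\item $\int\vartheta(X)\,dm_\alpha=0$ for every closed $1$-form $\vartheta$.
\end{enumerate}
\end{lem}

\begin{proof}
At $(x_0,y_0)$, the form $\omega_\alpha$ can pair $\fg_{\pm\alpha'}$ only with $\fg_{\mp\alpha'}$. This pairing is a non-zero multiple of the value of $w_\alpha$ on the coroot of $\alpha'$, which is $1$ if $\alpha'=\alpha$ and $0$ otherwise. This proves (1).

It also shows that the density in (2) is continuous and nowhere zero. The space of distinct pairs in $\partial_\infty\Gamma$ is connected, so the density has a constant sign $\epsilon_\alpha$.

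Since $w_{\alpha'}$ is admissible, $L_{\alpha\alpha'}$ is non-zero and has the sign $\epsilon_\alpha$. On the other hand, \eqref{eq:replace} and Stokes' theorem give
\[
L_{\alpha\alpha'}-L_{\alpha'\alpha}=\langle d(\tau_\alpha\wedge\tau_{\alpha'}\wedge T)\rangle=0 .
\]
So all the $\epsilon_\alpha$ agree, and we orient $\M$ to make them positive. This proves (2) and (3), because $\sum b_{\alpha'}\tau_{\alpha'}(X)=1$.

Finally, the integral in (4) equals $-\langle d(\vartheta\wedge\tau_\alpha\wedge T)\rangle=0$.
\end{proof}

\section{Resonant states at zero}\label{sec:res}

\subsection{The resolvent}
Let $\cR^j\subset\D^j$ be the space of currents $u$ with $\supp u\subset W^u$, $\WF(u)\subset N^-$, and $\Lie^ku=0$ for some $k$. Let $\cR^j_0=\cR^j\cap\ker\iota_X$. Since $\Lie\tau=0$,
\begin{equation}\label{eq:split}
\cR^j=\cR^j_0\oplus\tau\wedge\cR_0^{j-1}.
\end{equation}
For a closed orbit $c$, let $\ell_c$ be its period, $\ell^\sharp_c$ its primitive period, and $P_c$ the linearized Poincar\'e map of $\phi^{-\ell_c}$.

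\begin{prop}[Dyatlov--Guillarmou]\label{prop:DG}~
\begin{enumerate}
\item For $u\in\D^j$, the current $R(s)u=\int_0^\infty e^{-st}(\phi^{-t})^*u\,dt$, defined for $\operatorname{Re}s\gg1$, continues meromorphically to $\C$. The continuation has wavefront set in the union of $N^-$ and the forward flow-out of $\WF(u)$, and it is meromorphic with values in such currents. The operator $R(s)$ inverts $\Lie+s$ and commutes with $d$ and $\iota_X$.
\item The spaces $\cR^j$ are finite dimensional. There is a projection $\Pi:\D^j\to\cR^j$ such that, near $0$,
\[
R(s)=\sum_{k\geq0}s^{-k-1}(-\Lie)^k\Pi+R_0+O(s).
\]
\item The sum over all closed orbits
\[
F_j(s)=\sum_c\frac{\ell^\sharp_c\,e^{-s\ell_c}\tr\wedge^{n-1+j}P_c}{|\det(1-P_c)|}
\]
continues meromorphically to $\C$, and its residue at $0$ is $\dim\cR^j_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Near $\K$ this is \cite[Theorems 1, 2 and 4]{DG16}, together with the wavefront bound for the resolvent proved there. These results apply to every basic set by \cite{DG18}. Their cones $E^*_+$ and $E^*_-$ are $N^-|_{W^u}$ and $N^+|_{W^s}$. By Lemma \ref{lem:tails}(2), the local resolvent is the restriction of $R(s)$ to a small neighbourhood of $\K$.

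To pass to $\M$, pair $R(s)u$ with a compactly supported form. By Lemma \ref{lem:tails}(2), only a compactly supported part of $u$ matters. After flowing for a finite time, this part is the sum of a current supported near $\K$ and a compactly supported current vanishing near $W^s$. For the latter, the integral defining $R(s)$ is locally finite by \eqref{eq:escape}, hence entire. The test form is treated in the same way in backward time.
\end{proof}

The constant term of $(\Lie+s)R(s)=1$ gives the homotopy formula
\begin{equation}\label{eq:homotopy}
1-\Pi=d\,\iota_XR_0+\iota_XR_0\,d .
\end{equation}

\subsection{Cohomology}
\begin{lem}\label{lem:cohomology}
The inclusion $\cR^\bullet\subset\D^\bullet$ induces an isomorphism in cohomology, and multiplication by $T$ induces isomorphisms $H^j(\K,\R)\simeq H^j(\D^\bullet)$. In particular:
\begin{enumerate}
\item the closed elements of $\D^0$ are the multiples of $T$;
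\item $H^1(\D^\bullet)$ consists of the classes of $\vartheta\wedge T$, with $[\vartheta]\in H^1(\Gamma,\R)$;
\item a closed $u\in\D^2$ is exact if and only if $\langle\vartheta\wedge u\rangle=0$ for all such $\vartheta$.
\end{enumerate}
The cohomology is unchanged if wavefront sets are also required to avoid a given closed cone disjoint from $N^-$.
\end{lem}

\begin{proof}
The first claim follows from \eqref{eq:homotopy}.

Currents whose wavefront set avoids a closed cone form a complex of fine sheaves. It resolves $\R$: using a parametrix of the Laplacian, a closed current is locally the sum of a smooth closed form and the differential of a current with no larger wavefront set. The closed subsets of the sets $B^+$ form a paracompactifying family of supports. Therefore
\[
H^j(\D^\bullet)=\varinjlim_BH^{n-1+j}(\M,\M\setminus B^+).
\]
The set $\M\setminus B^+$ is invariant under the backward flow. By \eqref{eq:escape}, this flow pushes every compact subset of $\M\setminus W^u$ into it. So its inclusion in $\M\setminus W^u$ is a weak homotopy equivalence, and the limit is $H^{n-1+j}(\M,\M\setminus W^u)$.

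By Alexander--Poincar\'e duality, the last group is $H^j(W^u)=H^j(\K)$. The isomorphism is multiplication by the fundamental class of $W^u$, which is $T$. Now (1) and (2) follow from Lemma \ref{lem:tails}(3), and (3) is Poincar\'e duality on $\K$.
\end{proof}

\subsection{The extreme degrees}
\begin{lem}\label{lem:extreme}
One has $\cR_0^j=0$ unless $j\in\{0,1,2\}$. The $T_\alpha$ form a basis of $\cR^0=\cR^0_0$, and the $S_\alpha$ form a basis of $\cR^2_0$. Moreover,
\begin{equation}\label{eq:order}
\ord_{s=0}\zeta_\bb=\dim\cR_0^1-2r .
\end{equation}
\end{lem}

\begin{proof}
Let $c$ correspond to $[\gamma]$. For a positive root $\beta$, write $\beta_c=\beta(\lambda(\gamma))$, which is comparable to $\ell_c$. By Fact \ref{fact:hitchin}(1), the eigenvalues of $P_c$ are the numbers $e^{\pm\beta_c}$. Hence
\[
\frac{\tr\wedge^{n-1+j}P_c}{|\det(1-P_c)|}=\prod_{\beta>0}(1-e^{-\beta_c})^{-2}\sum_{|I|-|I'|=j-1}\exp\Big(-\sum_{\beta\in I}\beta_c-\sum_{\beta\in I'}\beta_c\Big),
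\]
where $I$ and $I'$ range over sets of positive roots.

For $\alpha\in\Delta$, Fact \ref{fact:hitchin}(3) says that the smooth potential with periods $-\alpha_c$ has pressure zero. So $\sum_c\ell_c^\sharp e^{-s\ell_c-\alpha_c}$ converges for $\operatorname{Re}s>0$, and it has a simple pole of residue $1$ at $0$ \cite[Chapter 6]{PP90}.

A term involving at least two roots, or a non-simple root, is $O(e^{-\alpha_c-\varepsilon\ell_c})$ for some $\alpha\in\Delta$ and $\varepsilon>0$. Its sum over $c$ is therefore holomorphic near $0$. For $j\neq1$ the prefactor $1+O(e^{-\varepsilon\ell_c})$ can be dropped for the same reason. By Proposition \ref{prop:DG}(3), $\dim\cR_0^j$ equals $r$ for $j=0,2$, and it equals $0$ for $j\notin\{0,1,2\}$.

The $T_\alpha$ lie in $\cR^0_0$ and the $S_\alpha$ lie in $\cR_0^2$. Both families are independent, because by Lemma \ref{lem:measures} the integral of $\tau\wedge\omega_\alpha\wedge T_{\alpha'}\wedge T^+_{\alpha''}$ is non-zero exactly when the three roots agree.

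Finally, $\zeta_\bb'/\zeta_\bb=\sum_c\ell_c^\sharp e^{-s\ell_c}=\sum_j(-1)^{j-1}F_j$, which gives \eqref{eq:order}.
\end{proof}

\begin{lem}\label{lem:proj}
For every smooth function $f$,
\[
\Pi(fT)=\sum_\alpha\frac{\int f\,dm_\alpha}{m_\alpha(\K)}\,T_\alpha .
\]
\end{lem}

\begin{proof}
The current $\tau\wedge\omega_\alpha\wedge T^+$ is killed by $\Lie$. Applying it to $(\Lie+s)R(s)(fT)=fT$ gives
\[
s\,\langle\tau\wedge\omega_\alpha\wedge R(s)(fT)\rangle=\int f\,dm_\alpha .
\]
We know that $\Pi(fT)=\sum c_\alpha T_\alpha$ for some $c_\alpha$. Taking residues at $0$ and using Lemma \ref{lem:measures}(1), we get $c_\alpha m_\alpha(\K)=\int f\,dm_\alpha$.
\end{proof}

\section{The order of vanishing}\label{sec:order}

\subsection{Closed states and their variance}
For $[\vartheta]\in H^1(\Gamma,\R)$, put $f=\vartheta(X)$ and $u_\vartheta=\Pi(\vartheta\wedge T)$. Lemmas \ref{lem:measures}(4) and \ref{lem:proj} give $\Pi(fT)=0$. Together with \eqref{eq:homotopy}, this yields
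\begin{equation}\label{eq:utheta}
\iota_Xu_\vartheta=0,\qquad u_\vartheta=\vartheta\wedge T-dR_0(fT).
\end{equation}
Let $E=d\cR^0\subset\cR_0^1$. By Lemma \ref{lem:cohomology}, $\dim E=r-1$, and the closed elements of $\cR^1$ are the sums $u_\vartheta+e$ with $e\in E$. They are killed by $\iota_X$ and form a space of dimension $2g+r-1$.

For a second class $[\vartheta']$, with $f'=\vartheta'(X)$, define
\[
V_\alpha(\vartheta',\vartheta)=\langle f'\tau\wedge\omega_\alpha\wedge R_0(fT)\rangle .
\]
Since $R(s)(fT)$ is holomorphic at $0$, this is the value at $0$ of the holomorphic function
\begin{equation}\label{eq:laplace}
s\longmapsto\int_0^\infty e^{-st}\int f'\cdot(f\circ\phi^{-t})\,dm_\alpha\,dt .
\end{equation}

\begin{lem}\label{lem:variance}
If $[\vartheta]\neq0$, then $V_\alpha(\vartheta,\vartheta)>0$.
\end{lem}

\begin{proof}
For $s>0$, let $g_s=\int_0^\infty e^{-st}f\circ\phi^{-t}\,dt$. When $f'=f$, the function \eqref{eq:laplace} equals $s\|g_s\|^2_{L^2(m_\alpha)}$. Hence $V_\alpha(\vartheta,\vartheta)\geq0$. If this number is zero, then $g_s$ stays bounded in $L^2$ as $s\to0$, and a weak limit $g_0$ solves $Xg_0=f$.

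We conclude with Liv\v sic's argument \cite{Li72}. Write $\vartheta=d\Theta$ on $\widetilde\M$. The function $\Theta-g_0$ is flow invariant on the lift of $\K$. It is thus a measurable function $\Psi$ of a pair of points of $\partial_\infty\Gamma$, and $\Psi\circ\gamma=\Psi+\int_\gamma\vartheta$.

By Lemma \ref{lem:measures}(2), $m_\alpha$ has local product structure, so it is ergodic by Hopf's argument. Choose a compact set carrying more than half of $m_\alpha$ on which $g_0$ is continuous. Almost any two points of a strong stable leaf visit this set simultaneously at arbitrarily large times, while their distance tends to $0$. So $\Psi$ takes the same value at both points. The same holds on unstable leaves. By Fubini's theorem $\Psi$ is almost everywhere constant, and therefore $[\vartheta]=0$.
\end{proof}

For $Y\in\D^0$ with $\iota_XY=0$, Stokes' theorem and \eqref{eq:replace} give
\[
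\langle\vartheta'\wedge\tau\wedge dY\rangle=\sum_\alpha b_\alpha\langle f'\tau\wedge\omega_\alpha\wedge Y\rangle .
\]
For $Y\in\cR^0$ this vanishes by Lemma \ref{lem:measures}(1) and (4). By \eqref{eq:utheta} we obtain, for all $e\in E$,
\begin{equation}\label{eq:Q}
Q_\bb(\vartheta',\vartheta):=-\langle\vartheta'\wedge\tau\wedge(u_\vartheta+e)\rangle=\langle\tau\wedge\vartheta'\wedge\vartheta\wedge T\rangle+\sum_\alpha b_\alpha V_\alpha(\vartheta',\vartheta).
\end{equation}

\subsection{The middle degree}
Set $\cY=\{u\in\cR^1_0\mid\tau\wedge u\in d\cR^1\}$.

\begin{prop}\label{prop:formula}
For every admissible $\bb$, one has $E\subset\cY$ and
\[
\ord_{s=0}\zeta_\bb=2g-2+\dim(\cY/E).
\]
\end{prop}

\begin{proof}
We have $S_\alpha=d\,\Pi(\tau_\alpha\wedge T)$, so $\cR_0^2\subset d\cR^1$. By \eqref{eq:split},
\begin{equation}\label{eq:image}
d\cR^1=\cR_0^2\oplus\tau\wedge\cY .
\end{equation}
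The identity $\tau\wedge dT_\alpha=b_\alpha S_\alpha-d(\tau\wedge T_\alpha)$ shows that $E\subset\cY$.

Adding the dimensions of the kernel and the image of $d$ on $\cR^1$, we find
\[
\dim\cR^1_0+r=\dim\cR^1=(2g+r-1)+(r+\dim\cY).
\]
Now use \eqref{eq:order} and $\dim E=r-1$.
\end{proof}

\begin{prop}\label{prop:YE}
If $\bb$ is dominant, then $\cY=E$.
\end{prop}

\begin{proof}
The operator $\Lie$ is nilpotent on $\cY$ and vanishes on $E$. If $\cY\ne E$, there is therefore $u\in\cY\setminus E$ with $\Lie u=dY$ for some $Y=\sum c_\alpha T_\alpha$.

\emph{Step 1: $u$ is closed.} The current $\tau\wedge u$ is closed, and $d\tau\wedge u\in\cR_0^3=0$. So $\tau\wedge du=0$, that is,
\[
du=\tau\wedge\iota_Xdu=\tau\wedge dY .
\]
With $\cc=\sum b_\alpha c_\alpha w_\alpha$, it follows that
\[
d(u+\tau\wedge Y)=d\tau\wedge Y=\sum_\alpha b_\alpha c_\alpha S_\alpha=d\,\Pi(\tau_\cc\wedge T).
\]
Closed elements of $\cR^1$ are killed by $\iota_X$. Applying $\iota_X$ to $u+\tau\wedge Y-\Pi(\tau_\cc\wedge T)$ thus gives $Y=\Pi(\tau_\cc(X)T)$. By Lemmas \ref{lem:proj} and \ref{lem:measures}(3), this reads
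\[
c_\alpha=\frac{\sum_{\alpha'}L_{\alpha\alpha'}b_{\alpha'}c_{\alpha'}}{\sum_{\alpha'}L_{\alpha\alpha'}b_{\alpha'}}\qquad\text{for all }\alpha\in\Delta .
\]
So each $c_\alpha$ is an average, with positive weights, of those $c_{\alpha'}$ for which $b_{\alpha'}>0$. Considering the largest of the latter shows that they are all equal, and then all the $c_\alpha$ are equal. Hence $Y$ is a multiple of $T$, and $du=\tau\wedge dY=0$.

\emph{Step 2: $u$ is exact.} Write $u=u_\vartheta+e$ with $e\in E$. Since $\tau\wedge u$ is exact, $Q_\bb(\vartheta,\vartheta)=0$. By \eqref{eq:Q}, this says $\sum b_\alpha V_\alpha(\vartheta,\vartheta)=0$. Lemma \ref{lem:variance} gives $[\vartheta]=0$, so $u\in E$. This is a contradiction.
\end{proof}

Propositions \ref{prop:formula} and \ref{prop:YE} prove Theorem \ref{thmA}, hence Corollary \ref{corB}, and also the inequality in Theorem \ref{thmD}. Combined with \eqref{eq:image} and the description of the closed states, they give the following.

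\begin{lem}\label{lem:span}
If $\bb$ is dominant, then $\cR^1$ is spanned by the currents $dT_\alpha$, $\tau\wedge T_\alpha$, $\Pi(\tau_\alpha\wedge T)$ and $\Pi(\vartheta\wedge T)$, where $\alpha\in\Delta$ and $[\vartheta]\in H^1(\Gamma,\R)$.\qed
\end{lem}

\section{Poincar\'e series}\label{sec:poincare}

In this section $\bb$ is dominant.

\subsection{Chords}
Let $\cG=K\cdot(x_0,y_0)$ be the set of pairs $(x,x^\perp)$, where $x^\perp$ is the flag orthogonal to $x$. Let $\widetilde\cG\subset\widetilde\M$ be the union of the orbits above $\cG\cap\Omega$. Its points are the classes of elements $k\exp Y$ with $k\in K$ and $Y\in\fa$, and $t=\bb(Y)$ is a time function on it. Since $\theta=dY$ on $KA$,
\begin{equation}\label{eq:legendrian}
\tau=dt\text{ on }\widetilde\cG,\qquad\text{and every $\tau_\alpha$ is exact on }\widetilde\cG .
\end{equation}
The conormal bundle of $\widetilde\cG$ misses $N^+\cup N^-$, because $\cG$ is a graph over either factor.

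Choose $\kappa\in C^\infty(\F)$ equal to $1$ near $\Lambda$, with support so close to $\Lambda$ that $(x,x^\perp)$ and $(x^\perp,x)$ lie in $\Omega$ for all $x\in\supp\kappa$. With $[\widetilde\cG]$ the current of integration, define currents of degree $n$ on $\widetilde\M$ by
\[
I=(\kappa\circ\pi_+)\,[\widetilde\cG],\qquad I'=(\kappa\circ\pi_-)\,[\widetilde\cG].
\]
A \emph{$\gamma$-chord} is an orbit in $\supp I\cap\gamma\supp I'$. Its \emph{length} is the constant value of $t-t\circ\gamma^{-1}$ along it.

\begin{lem}\label{lem:chords}
For each $\gamma$, the lengths of the $\gamma$-chords are bounded. For all but finitely many $\gamma$, there is exactly one $\gamma$-chord of non-negative length. Its length is $\bb(\mu(\gamma))$, both cutoffs equal $1$ near it, and $\widetilde\cG$ meets $\gamma\widetilde\cG$ transversally along it, with a sign independent of $\gamma$.
\end{lem}

\begin{proof}
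The points of $\cG\cap\gamma\cG$ are the pairs $k(x_0,y_0)$ for which $\gamma=k\exp(Y)k'^{-1}$ with $k'\in K$ and $Y\in\fa$. Here $Y=w\mu(\gamma)$ for an element $w$ of the Weyl group, and the length is $\bb(Y)$. This proves the first claim.

If $\mu(\gamma)$ is regular, as it is for all but finitely many $\gamma$, there is one such point for each $w$. The intersection is transverse there, because no root vanishes on $Y$.

Consider chords of distinct elements $\gamma_j$, with $w$ fixed, $k_j\to k$ and $\gamma_j\to z$. By Fact \ref{fact:hitchin}(1), $\xi(z)=kwx_0$. Since $k(x_0,y_0)\in\Omega$, the flag $wx_0$ is transverse to $y_0$ or to $x_0$. So $w$ is the identity or the longest element. In the second case the length is $-\bb(\mu(\gamma_j^{-1}))$, which tends to $-\infty$.

For $w=e$, the flags $kx_0$ and $k'y_0$ approach $\Lambda$ as $\gamma\to\infty$, by Fact \ref{fact:hitchin}(1) applied to $\gamma$ and $\gamma^{-1}$. So both cutoffs equal $1$ nearby. The sign is constant because the elements of $G$ with regular Cartan projection form a connected set.
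\end{proof}

\subsection{The value at zero as a linking number}
Let $h\in C_c^\infty((0,1))$ have integral $1$, and let $H(t)=\int_{-\infty}^th$. For a large constant $a$, set
\[
U=H(t-a)\,I,\qquad U'=H(-t)\,I',\qquad Z=\sum_{\gamma\in\Gamma}\gamma_*dU,\qquad Z'=\sum_{\gamma\in\Gamma}\gamma_*dU'.
\]
The current $dI$ vanishes near $\pi_+^{-1}(\Lambda)$, and $dI'$ vanishes near $\pi_-^{-1}(\Lambda)$. By \eqref{eq:escape}, the two sums are therefore locally finite, and they define closed currents on $\M$. We have $Z\in\D^2$, while $Z'$ is supported in some $B^-$.

The supports of $U$ and $\gamma_*U'$ meet only along chords of length at least $a$. We take $a$ so large that all such chords are of the kind described in Lemma \ref{lem:chords}. All the products below are then well defined.

\begin{lem}\label{lem:orth}
The current $Z$ is exact in $\D^\bullet$. Moreover, $\int u\wedge Z'=0$ for every $u\in\cR^1$, and for $u=\vartheta\wedge T$ with $[\vartheta]\in H^1(\Gamma,\R)$.
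\end{lem}

\begin{proof}
On $\widetilde\M$, the currents $dU\wedge T^+$ and $T\wedge dU'$ are closed and have compact support in $\widetilde\cG$. They therefore annihilate every $1$-form that is exact on $\widetilde\cG$. For the first current, this gives $\langle\vartheta\wedge Z\rangle=0$ for all $\vartheta$, so $Z$ is exact by Lemma \ref{lem:cohomology}(3). For the second, using \eqref{eq:legendrian}, it gives
\[
\int\sigma\wedge T\wedge Z'=0\qquad\text{for }\sigma=\vartheta\text{ and for }\sigma=\tau_\alpha .
\]

We now go through the generators in Lemma \ref{lem:span}. The $dT_\alpha$ pair to zero with $Z'$ by Stokes' theorem. Near $\pi_-^{-1}(\Lambda)$ we have $dU'=-h(-t)\,dt\wedge I'$, and $\tau\wedge dt\wedge I'=0$ by \eqref{eq:legendrian}. This handles the $\tau\wedge T_\alpha$.

Finally, $d(\sigma\wedge T)$ is $0$ or $S_\alpha$, and $R_0S_\alpha=0$ because $R(s)S_\alpha=S_\alpha/s$. By \eqref{eq:homotopy}, $\Pi(\sigma\wedge T)$ differs from $\sigma\wedge T$ by the differential of a current with wavefront set in $N^-$. So it pairs to zero with $Z'$ as well.
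\end{proof}

Let $S\in\D^1$ be any current with $dS=Z$ and $\WF(S)\cap\WF(Z')=\emptyset$. By Lemmas \ref{lem:cohomology} and \ref{lem:orth}, such an $S$ exists, and $\int S\wedge Z'$ does not depend on its choice. There is a sign $\epsilon$ such that $\int U\wedge\gamma_*dU'=\epsilon$ for all but finitely many $\gamma$, by Lemma \ref{lem:chords}. We may thus define
\begin{equation}\label{eq:lk}
\operatorname{lk}(U,U')=\int_\M S\wedge Z'+\sum_{\gamma\in\Gamma}\Big(\epsilon-\int_{\widetilde\M}U\wedge\gamma_*dU'\Big).
\end{equation}

\begin{prop}\label{prop:lk}
$\eta_\bb$ is holomorphic at $0$, and $\epsilon\,\eta_\bb(0)=\operatorname{lk}(U,U')$.
\end{prop}

\begin{proof}
Consider the meromorphic function $P(s)=\int R(s)\iota_XZ\wedge Z'$. The polar coefficients of $R(s)\iota_XZ$ at $0$ lie in $\cR^1$, so $P$ is holomorphic at $0$ by Lemma \ref{lem:orth}.

Since $Z$ is exact, $\Pi Z=dv$ for some $v\in\cR^1$. By \eqref{eq:homotopy} we may take $S=\iota_XR_0Z+v$. Lemma \ref{lem:orth} then gives $P(0)=\int S\wedge Z'$.

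Next, $\iota_XdU=h(t-a)I$. For $\operatorname{Re}s\gg1$ it follows that
\[
R(s)\iota_XZ=\sum_\gamma\gamma_*\big(H_s(t-a)\,I\big),\qquad H_s(t)=\int_{-\infty}^te^{-s(t-t')}h(t')\,dt' .
\]
The pairing with $Z'$ is computed chord by chord, since the long chords are uniformly transverse and the weights decay exponentially. By Lemma \ref{lem:chords},
\[
P(s)=\epsilon\sum_\gamma q_s\big(\bb(\mu(\gamma))-a\big),\qquad q_s(\ell)=\int H_s(\ell-t)\,h(t)\,dt .
\]
Here $q_s(\ell)$ is entire in $s$. For $\ell\geq2$ it equals $e^{-s\ell}\hat h(s)^2$, where $\hat h(s)=\int e^{st}h(t)\,dt$. So $\epsilon P(s)$ differs from $e^{sa}\hat h(s)^2\eta_\bb(s)$ by a finite sum of entire functions.

As $\hat h(0)=1$, the series $\eta_\bb$ is holomorphic at $0$, and
\[
\eta_\bb(0)=\epsilon P(0)+\sum_\gamma\Big(1-q_0\big(\bb(\mu(\gamma))-a\big)\Big).
\]
Finally $H_0=H$, so $\epsilon\,q_0(\bb(\mu(\gamma))-a)=\int U\wedge\gamma_*dU'$.
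\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
Add to $G$ a factor $\PSL(2,\R)$, and to $\rho$ a Fuchsian representation into it. Extending $\bb$ by zero keeps it dominant and does not change $\eta_\bb$. Let $\bb_\circ$ be twice the fundamental weight of the new factor. It is dominant, and $\bb_\circ(\mu(\gamma))=d(o,\gamma o)$ is the displacement of a point $o$ of the hyperbolic plane. By \cite{DR24}, the sum of $e^{-sd(o,\gamma o)}$ over $\gamma\neq e$ takes the value $1/\chi(\Sigma)-1$ at $s=0$. Hence $\eta_{\bb_\circ}(0)=1/\chi(\Sigma)$, and it remains to show that $\eta_\bb(0)=\eta_{\bb_\circ}(0)$.

Use Lemma \ref{lem:timechange} to identify the manifolds associated to $\bb$ and $\bb_\circ$. The complex $\D^\bullet$, the currents $T$, $I$, $I'$ and the sign $\epsilon$ are the same for both. Only the time function changes, from $t$ to some $t_\circ$. This gives new currents $U_\circ,U'_\circ$.

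On each orbit of $\widetilde\cG$, both time functions increase from $-\infty$ to $+\infty$. So $U_\circ-U$ and $U'_\circ-U'$ have compact support. For large $a$, the supports of $U$ and $U_\circ$ therefore meet the translates of the supports of $U'$ and $U_\circ'$ only along long chords. Thus \eqref{eq:lk} makes sense for all four pairs. By Lemma \ref{lem:cohomology}, we may choose $S$ with wavefront set avoiding those of $Z'$ and of $\sum_\gamma\gamma_*(U'_\circ-U')$.

First replace $U$ by $U_\circ$. We can replace $S$ by $S_\circ=S+\sum_\gamma\gamma_*(U_\circ-U)$. The first term of \eqref{eq:lk} then increases by
\[
\sum_\gamma\int(U_\circ-U)\wedge\gamma_*dU',
\]
and the second term decreases by the same amount.

Now replace $U'$ by $U'_\circ$. Applying Stokes' theorem on $\M$, and then on $\widetilde\M$, the first term increases by
\[
(-1)^{n+1}\sum_\gamma\int dU_\circ\wedge\gamma_*(U'_\circ-U')=\sum_\gamma\int U_\circ\wedge\gamma_*d(U'_\circ-U').
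\]
Again the second term decreases by the same amount. Hence $\operatorname{lk}(U,U')=\operatorname{lk}(U_\circ,U'_\circ)$, and Proposition \ref{prop:lk} concludes the proof.\qed

\section{Examples}\label{sec:examples}

\subsection{Convex projective surfaces}
For $G=\PSL(3,\R)$, Hitchin representations are the holonomies of convex projective structures on $\Sigma$. The Hilbert length of a closed geodesic is given by half the sum of the two fundamental weights. By Theorem \ref{thmA}, the zeta function of the Hilbert geodesic flow vanishes at $0$ to order $2g-2$. The results of \cite{DZ17} do not apply to this flow, which is not smooth unless the structure is hyperbolic.

\subsection{Other split groups}
The Hitchin components of $\mathrm{PSp}(2k,\R)$, $\mathrm{SO}(k,k+1)$ and $G_2$ embed in those of $\PSL(d,\R)$, for $d=2k$, $2k+1$ and $7$ respectively. Each fundamental weight of these groups is a positive multiple of the restriction of a fundamental weight of $\PSL(d,\R)$. So Theorems \ref{thmA} and \ref{thmC} hold for them too.

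\subsection{Pairs of hyperbolic metrics}
We finish the proof of Theorem \ref{thmD}. Let $G=\PSL(2,\R)^2$, with fundamental weights $w_1,w_2$, and let $\Sigma_i$ be the hyperbolic surface defined by $\rho_i$.

Suppose that $Q_\bb(\cdot,\vartheta)=0$ for some $[\vartheta]\neq0$. The current $\tau\wedge u_\vartheta$ is closed, because $\cR^3_0=0$. It is then exact by Lemma \ref{lem:cohomology}(3), so $u_\vartheta\in\cY\setminus E$. By Proposition \ref{prop:formula}, it therefore suffices to find an admissible $\bb$ for which $Q_\bb$ is degenerate.

Identify the manifolds associated to $\bb$, $w_1$ and $w_2$ by Lemma \ref{lem:timechange}. The closed elements of $\cR^1$ are killed by $\iota_X$, so they are the same for the three flows. The invariant $1$-form depends linearly on $\bb$, up to exact forms, and exact forms do not affect $Q_\bb$. Hence
\[
Q_\bb=b_1Q_{w_1}+b_2Q_{w_2}.
\]
The manifold associated to $w_i$ projects to $T^1\Sigma_i$. On $\K$ this projection is a conjugacy to the geodesic flow, up to a constant rescaling of time. It takes the measure belonging to the $i$-th root to a fixed multiple of the Liouville measure.

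Choose $\vartheta$ and $\vartheta'$ pulled back from $\Sigma_i$. Then $\tau\wedge\vartheta'\wedge\vartheta=0$, since all three forms vanish on the fibres of $T^1\Sigma_i\to\Sigma_i$. Also \eqref{eq:laplace} is symmetric in $f$ and $f'$, by the involution $v\mapsto-v$. By \eqref{eq:Q} and Lemma \ref{lem:variance}, $Q_{w_i}$ is a positive definite symmetric form on $H^1(\Gamma,\R)$ that depends only on the marked surface $\Sigma_i$.

Fix $\rho_1$, and let $\rho_2=\rho_1\circ\delta^N$, where $\delta$ is a Dehn twist along a non-separating curve. Then $Q_{w_2}$ is the pull-back of $Q_{w_1}$ by the $N$-th power of a non-trivial transvection. The minimum $c_N>0$ of $Q_{w_1}(\vartheta,\vartheta)/Q_{w_2}(\vartheta,\vartheta)$ is therefore $O(N^{-2})$, and $Q_\bb$ is degenerate for $\bb=w_1-c_Nw_2$.

On the other hand, $\delta^N$ sends generators to words of length $O(N)$. So $w_2(\lambda(\gamma))\leq CN\,w_1(\lambda(\gamma))$ for all $\gamma$, with $C$ independent of $N$. Thus $\bb$ is admissible for large $N$.\qed

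\end{document}
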